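\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cc}{\mathsf{cc}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\sep}{\mathsf{sep}}
\newcommand{\tp}{\mathsf{tp}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CMSO}{\mathsf{CMSO}_2}

\title{Finding and counting sparse induced subgraphs in time $\Oh(1.6181^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many problems ask for a heaviest induced subgraph that is sparse in a prescribed way, for instance a forest, a planar graph, or a graph of bounded treewidth satisfying a $\CMSO$ formula.
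The general running time bound for these problems on $n$-vertex graphs has been $\Oh(1.7347^n)$, which is the cost of listing all potential maximal cliques.
We improve it to $\Oh(1.6181^n)$ and extend it to every proper minor-closed class.
For bounded treewidth our algorithm also counts the solutions, which settles the exponential-time case of a question of Fomin, Todinca, and Villanger.
The main tool assigns to each solution a single decomposition of the graph, all of whose parts are cut out by minimal separators of $n+1$ fixed auxiliary graphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout the paper, graphs are finite, undirected, and simple, and $n$ is the number of vertices of the input graph $G$.
Fix an integer $t$ and a formula $\psi$ of counting monadic second-order logic ($\CMSO$) with one free vertex set variable.
A \emph{$(t,\psi)$-solution} in $G$ is a pair $(F,U)$ with $U\subseteq F\subseteq V(G)$ such that $G[F]$ has treewidth at most $t$ and satisfies $\psi(U)$.
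Given weights on vertices, one looks for a solution that maximizes the weight of $U$.
This formulation covers {\sc Weighted Feedback Vertex Set}, {\sc Even Cycle Transversal}, {\sc Maximum Induced Outerplanar Subgraph}, {\sc Longest Induced Path}, and many induced packing problems.

Brute force takes time $2^n\cdot n^{\Oh(1)}$.
The general method for doing better is dynamic programming over the \emph{potential maximal cliques} (PMCs) of Bouchitt\'e and Todinca~\cite{BT01}.
Fomin and Villanger~\cite{FV10} listed all PMCs in time $\Oh(1.7347^n)$.
Within the same bound they found a largest induced subgraph of treewidth at most $t$, and an induced copy of a given graph of treewidth at most $t$.
Fomin, Todinca, and Villanger carried this running time over to {\sc Maximum Induced Planar Subgraph}~\cite{FTV11} and to $(t,\psi)$-solutions for all $t$ and $\psi$~\cite{FTV15}.
Their algorithm may build the same solution in many ways, and they asked whether it can be made to count~\cite{FTV15}.

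Faster algorithms exist for particular problems.
For unweighted {\sc Feedback Vertex Set}, Xiao and Nagamochi~\cite{XN15} obtained $\Oh(1.7266^n)$ by branching.
Monotone local search~\cite{FGLS19} turns a $c^k\cdot n^{\Oh(1)}$-time algorithm for deleting $k$ vertices into one running in time $(2-1/c)^{n+o(n)}$.
Applied to the algorithm of Li and Nederlof~\cite{LN20}, it solves unweighted {\sc Feedback Vertex Set} in randomized time $\Oh(1.6297^n)$.
However, the base $2-1/c$ tends to $2$ as $c$ grows.
We know of no bound better than $\Oh(1.7347^n)$ for the general problem or for the planar one.

A natural target is $\varphi^n$, where $\varphi=(1+\sqrt5)/2<1.6181$.
Up to a polynomial factor, this is the bound of Fomin and Villanger~\cite{FV12} on the number of \emph{minimal separators}, and the states of the dynamic program correspond to minimal separators.
The PMCs describe its transitions, and no matching bound is known to us for them.

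\paragraph*{Our contribution.}
We reach this target, for counting as well as for optimization.

\begin{theorem}\label{thm:cmso}
Fix $t$ and $\psi$. Given a vertex-weighted graph $G$, one can in time $\Oh(1.6181^n)$ find a $(t,\psi)$-solution of maximum weight (if a solution exists), count the solutions of maximum weight, and count, for every $k$, the solutions $(F,U)$ with $|U|=k$.
\end{theorem}

\begin{theorem}\label{thm:minor}
Fix a proper minor-closed class $\Cc$. Given a graph $G$, one can in time $\Oh(1.6181^n)$
\begin{enumerate}[(a)]
\item find, for given vertex weights, a set $F$ of maximum weight with $G[F]\in\Cc$; and
\item count, for a given graph $H\in \Cc$, the sets $F$ such that $G[F]$ is isomorphic to $H$.
\end{enumerate}
\end{theorem}

The algorithms are deterministic and use exponential space.
Arithmetic operations on weights are counted as single steps.
More precisely, let $\sep(n)$ be the largest number of minimal separators in a graph on at most $n$ vertices.
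For every $\delta>0$ we obtain running time $\Oh(\sep(n+1)\cdot 2^{\delta n})$, so any better upper bound on $\sep(n)$ improves both theorems.

We follow the principle by which Grzesik, Klimo\v{s}ov\'a, Pilipczuk, and Pilipczuk~\cite{GKPP}, building on Lokshtanov, Vatshelle, and Villanger~\cite{LVV14}, solved {\sc Maximum Weight Independent Set} on $P_6$-free graphs.
Those graphs have too many PMCs to list.
Yet a solution needs only \emph{one} decomposition that respects it, so it suffices to steer that decomposition into a small family of candidates.
This idea has been developed further for hereditary graph classes~\cite{ACPRT21,CMPPR24,CCKPR25}.
We apply it to arbitrary graphs, where it yields the following statement.

\begin{theorem}\label{thm:packing}
Let $\Pp$ be a given family of nonempty connected vertex sets of $G$, and let $f$ map $\Pp$ to a commutative semiring.
Call $F\subseteq V(G)$ a \emph{$\Pp$-packing} if every component of $G[F]$ belongs to $\Pp$. Then
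\[
\sum_{F\text{ a $\Pp$-packing}}\ \prod_{P\in\cc(F)} f(P)
\]
can be computed with $\sep(n+1)\cdot(|\Pp|+1)\cdot n^{\Oh(1)}$ semiring operations and elementary steps.
\end{theorem}

The algorithm behind Theorem~\ref{thm:packing} is branching with memoization on connected components, a device going back to Robson~\cite{Robson86}.
What we add is the bound on its number of states.
We then deduce Theorems~\ref{thm:cmso} and~\ref{thm:minor} by cutting the unknown solution into small pieces, in the manner of Lipton and Tarjan~\cite{LT80}.
For counting, the cut must be canonical, and we verify this using a rounding idea from approximation schemes for {\sc Subset Sum}~\cite{KMPS03,BN21}.

\paragraph*{Organization.}
Section~\ref{sec:prelims} fixes notation and states the results that we quote, and Section~\ref{sec:over} outlines the argument.
Section~\ref{sec:toolbox} contains auxiliary lemmas.
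Theorem~\ref{thm:packing} is proved in Section~\ref{sec:regions}, and Theorems~\ref{thm:cmso} and~\ref{thm:minor} in Section~\ref{sec:cutting}.

\section{Preliminaries}\label{sec:prelims}

\paragraph*{Notation.}
We assume that $V(G)=\{1,\dots,n\}$, so the vertices are ordered.
We identify vertex sets with the subgraphs they induce, and $\cc(F)$ is the set of components of $G[F]$.
The closed and open neighborhoods of a set $A$ are $N[A]$ and $N(A)=N[A]\setminus A$.
Two sets are \emph{anti-complete} if they are disjoint and no edge joins them.

For integers $\alpha,\beta$ we write $[\alpha,\beta]=\{\alpha,\dots,\beta\}$.
For sets of integers we write $B+B'=\{b+b' : b\in B,\ b'\in B'\}$.
If $0<\varepsilon\le 1/2$, then $V(G)$ has at most $2^{h(\varepsilon)n}$ subsets of size at most $\varepsilon n$, where $h$ is the binary entropy function.
Note that $h(\varepsilon)\to0$ as $\varepsilon\to 0$.

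\paragraph*{Minimal separators.}
A component $D$ of $G-S$ is \emph{full} if $N(D)=S$.
A set $S$, possibly empty, is a \emph{minimal separator} if it has at least two full components.
The next bound is due to Fomin and Villanger~\cite{FV12}.
We recall a proof, which rephrases that of Gaspers and Mackenzie~\cite{GM18}.

\begin{proposition}\label{prop:sep}
We have $\sep(n)\le n\varphi^n$.
\end{proposition}
\begin{proof}
Taking the smaller of two full components shows that every minimal separator equals $N(B)$ for a connected set $B$ with $2|B|+|N(B)|\le n$.
Fix a vertex $v$ and grow a random set from $\{v\}$ as follows.
While the set has an unexamined neighbor, take the least one.
Add it with probability $\varphi^{-2}$, and reject it with the remaining probability $\varphi^{-1}$.
A set $B\ni v$ as above is the outcome with probability $\varphi^{-2(|B|-1)-|N(B)|}\ge\varphi^{-n}$.
Hence at most $\varphi^n$ such sets contain $v$.
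\end{proof}

\paragraph*{Semirings.}
All semirings and monoids are commutative.
For a semiring $\KK$ and a monoid $M$, the semiring $\KK[M]$ consists of finite formal sums $\sum_{m\in M}a_m[m]$ with $a_m\in\KK$, multiplied according to $[m][m']=[mm']$.
An operation on two sums with at most $N$ terms each takes $N^{\Oh(1)}$ operations in $\KK$ and products and comparisons in $M$.

\paragraph*{Gluing and types.}
Fix a graph on a vertex set $X$.
An \emph{$X$-graph} is a graph that contains this graph as an induced subgraph.
For $X$-graphs $J_1$ and $J_2$, the $X$-graph $J_1\oplus J_2$ is obtained from their disjoint union by identifying the two copies of the graph on $X$.
We also allow $X$-graphs to carry unary predicates whose values on $X$ are fixed.

The logic $\CMSO$ quantifies over vertices, edges, and sets of these, and can test the cardinality of a set modulo a constant.
The \emph{$q$-type} of an $X$-graph is the set of $\CMSO$ sentences it satisfies among those with quantifier rank and moduli at most $q$.
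The sentences may use the unary predicates, and the vertices of $X$ as constants.
The following facts are standard; see~\cite{CE12}.

\begin{proposition}\label{prop:types}
Fix $q$, $|X|$, and the number of unary predicates.
Then there are finitely many $q$-types, and the $q$-type of $J_1\oplus J_2$ depends only on those of $J_1$ and $J_2$.
For fixed $t$, one can test in polynomial time whether an $X$-graph has treewidth at most $t$, and if so compute its $q$-type.
Moreover, having treewidth at most $t$ is expressible in $\CMSO$.
\end{proposition}

Thus the $q$-types form a finite monoid under $\oplus$, whose identity is the type of the graph on $X$ alone.

\paragraph*{Minor-closed classes.}
Let $\Cc$ be a proper minor-closed class.
Membership in $\Cc$ can be tested in polynomial time~\cite{RS}, and there is a constant $d$ such that all graphs in $\Cc$ are $d$-degenerate~\cite{Mader67}.

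\begin{proposition}[\cite{AST90}]\label{prop:ast}
Every $p$-vertex graph in $\Cc$ has a set of $\Oh(\sqrt p)$ vertices whose removal leaves components with at most $2p/3$ vertices each.
\end{proposition}

Two $X$-graphs $J$ and $J'$ are \emph{$\Cc$-equivalent} if, for every $X$-graph $K$, we have $J\oplus K\in\Cc$ exactly when $J'\oplus K\in\Cc$.
This is a congruence for $\oplus$.
The linear bound of Baste, Sau, and Thilikos on the size of representatives, applied to the finitely many minor-minimal graphs outside $\Cc$, reads as follows.

\begin{proposition}[\cite{BST23}]\label{prop:rep}
There is a constant $c$, depending only on $\Cc$, such that every $X$-graph in $\Cc$ is $\Cc$-equivalent to an $X$-graph in $\Cc$ with at most $c(|X|+1)$ vertices.
\end{proposition}

\section{Overview}\label{sec:over}

\subsection{One decomposition for each solution}

A minimal separator is cheap to describe because one of its two sides is small.
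A PMC may instead have three large components.
Then two of them must be described, and this accounts for the base $1.7347$.
We avoid such transitions by removing only one small piece of the solution at a time.

Given a connected set $D$, consider its least vertex $v$.
Either $v$ is not in the solution and we delete it, or we guess the component $P$ of the solution that contains $v$ and delete $N[P]$.
We then recurse on the remaining components.
In this way each solution determines exactly one decomposition of $G$.

The sets $D$ that arise need not be full components of minimal separators of $G$, because the deleted vertices may be scattered.
However, every deleted vertex is a branching vertex $v$, or lies in or next to a piece containing one, and these branching vertices all precede $D$ in the order.
One new vertex adjacent to a prefix of the order therefore ties them together and gives $D$ a second full side.
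There are only $n+1$ prefixes.

\subsection{Canonical cuts}

A solution of bounded treewidth falls into components of size at most $\varepsilon n$ after deleting a set $X$ of $\Oh(t/\varepsilon)$ vertices.
We guess $X$ and list all possible components, at a cost of $2^{h(\varepsilon)n}$.
We then combine their types using Theorem~\ref{thm:packing}.
For optimization this is enough.

For counting, we make $X$ canonical by always taking the first separator that cuts off between $\varepsilon n/4$ and $\varepsilon n$ vertices.
We must then verify that no earlier separator would do.
Recording all the sizes that earlier separators can cut off would take linearly many bits.
But we only need to know whether one of these sizes lies in a \emph{long} interval, and $\Oh(\log n)$ bits determine this exactly.

\section{Toolbox}\label{sec:toolbox}

\paragraph*{Separators in solutions.}
We begin with two standard consequences of sparsity.

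\begin{lemma}\label{lem:chunk}
Let $L\ge4(t+1)$, and let $J$ be a graph of treewidth at most $t$ with more than $L$ vertices.
Then there is a set $Y$ of at most $t+1$ vertices such that some union $A$ of components of $J-Y$ satisfies $L/4\le |A|\le L$.
\end{lemma}
\begin{proof}
Take a rooted tree decomposition of width at most $t$.
For a node $x$, let $V_x$ be the set of vertices that occur in bags below $x$ but not in the bag of $x$.
At the root we have $|V_x|>L-t-1\ge L/4$.
Choose a deepest node $x$ with $|V_x|\ge L/4$, and let $Y$ be its bag.

The set $V_x$ is a union of components of $J-Y$.
Each of them lies in the union of $V_y$ and the bag of $y$ for some child $y$ of $x$, so it has fewer than $L/4+t+1\le L/2$ vertices.
Add these components to $A$ one at a time until $|A|\ge L/4$.
\end{proof}

\begin{lemma}\label{lem:shatter}
Fix a proper minor-closed class $\Cc$ and $\varepsilon>0$.
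Every $J\in\Cc$ with at most $n$ vertices has a set $X$ of $\Oh(\sqrt n)$ vertices such that all components of $J-X$ have at most $\varepsilon n$ vertices.
\end{lemma}
\begin{proof}
In each round, apply Proposition~\ref{prop:ast} to every component with more than $\varepsilon n$ vertices.
A round involves at most $1/\varepsilon$ components, and $\lceil\log_{3/2}(1/\varepsilon)\rceil$ rounds suffice.
\end{proof}

\paragraph*{Thickening.}
For an integer $\Delta\ge1$, the \emph{thickening} of a set $B\subseteq\mathbb Z$ is $B^+=B+[0,\Delta]$.

\begin{lemma}\label{lem:thick}
Let $B,B'\subseteq\mathbb Z$.
\begin{enumerate}[(a)]
\item We have $(B\cup B')^+=B^+\cup B'^+$ and $(B+B')^+=B^++B'$.
\item If $\beta-\alpha\ge\Delta$, then $B$ meets $[\alpha,\beta]$ if and only if $B^+$ meets $[\alpha+\Delta,\beta]$.
\item If $\Delta\le n$, then subsets of $[0,n]$ have at most $(2n+2)^{2n/\Delta+2}$ different thickenings.
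\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate.
In (b) the interval $[\alpha+\Delta,\beta]$ is nonempty.
So it meets $[b,b+\Delta]$ exactly when $b\le\beta$ and $b+\Delta\ge\alpha+\Delta$, that is, when $b\in[\alpha,\beta]$.
For (c), every maximal interval of $B^+$ has at least $\Delta+1$ elements and lies in $[0,n+\Delta]$.
There are thus at most $n/\Delta+1$ such intervals, and their endpoints determine $B^+$.
\end{proof}

\section{Capturing regions}\label{sec:regions}

For $i\in[1,n+1]$, let $G_i$ be the graph obtained from $G$ by adding a vertex $a$ adjacent exactly to $1,\dots,i-1$.

\begin{definition}
A set $D\subseteq V(G)$ is a \emph{region} if, for some $i$ and some set $A\ni a$ connected in $G_i$, it is a component of $G_i-N_{G_i}[A]$.
\end{definition}

\begin{lemma}\label{lem:few}
There are at most $n(n+1)\cdot\sep(n+1)$ regions.
\end{lemma}
\begin{proof}
Let $D$, $i$, $A$ be as in the definition, and let $S=N_{G_i}(D)$.
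Then $S\subseteq N_{G_i}(A)$.
Hence the component of $G_i-S$ that contains $A$ is full, and it differs from the full component $D$.
So $S$ is a minimal separator of $G_i$.
The region is determined by $i$, $S$, and any one of its vertices.
\end{proof}

The next lemma says that branching on the least vertex never leads outside the family of regions.

\begin{lemma}\label{lem:closed}
Every component of $G$ is a region.
Further, let $D$ be a region and let $v$ be its least vertex.
Then every component of $D\setminus\{v\}$ is a region, and so is every component of $D\setminus N_G[P]$, for each connected set $P$ with $v\in P\subseteq D$.
\end{lemma}
\begin{proof}
For the first assertion take $i=1$ and $A=\{a\}$.

Let $i$ and $A$ witness that $D$ is a region.
The vertices $1,\dots,i-1$ are adjacent to $a$, so $v\ge i$.
Hence $G_i$ is a subgraph of $G_{v+1}$, the set $A$ is connected in $G_{v+1}$, and
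\[
N_{G_{v+1}}[A]=N_{G_i}[A]\cup[1,v].
\]
This set contains $N_G(D)$, and by the choice of $v$ it meets $D$ exactly in $\{v\}$.
So each component of $D\setminus\{v\}$ is a component of $G_{v+1}-N_{G_{v+1}}[A]$.

The set $A\cup P$ is connected in $G_{v+1}$ because of the edge $av$.
Its closed neighborhood in $G_{v+1}$ contains $N_G(D)$ and meets $D$ exactly in $D\cap N_G[P]$.
So each component of $D\setminus N_G[P]$ is a component of $G_{v+1}-N_{G_{v+1}}[A\cup P]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
The \emph{value} of a $\Pp$-packing $F$ is $\prod_{P\in\cc(F)}f(P)$.
For $W\subseteq V(G)$, let $Z(W)$ be the sum of the values of all $\Pp$-packings contained in $W$.
Every component of a packing lies in one component of $W$, so
\begin{equation}\label{eq:prod}
Z(W)=\prod_{D\in\cc(W)}Z(D).
\end{equation}
Let $D$ be connected and let $v$ be its least vertex.
A packing in $D$ either avoids $v$, or consists of a unique component $P\ni v$ and an arbitrary packing in $D\setminus N[P]$.
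Therefore
\begin{equation}\label{eq:branch}
Z(D)=Z(D\setminus\{v\})+\sum_{P\in\Pp:\ v\in P\subseteq D}f(P)\cdot Z(D\setminus N[P]).
\end{equation}

We evaluate $Z(V(G))$ by applying \eqref{eq:prod} and \eqref{eq:branch} alternately, and store the value of each connected set in a search tree.
By Lemma~\ref{lem:closed}, every connected set that we meet is a region.
Each is processed once, at a cost of $(|\Pp|+1)\cdot n^{\Oh(1)}$.
The bound now follows from Lemma~\ref{lem:few}.
\end{proof}

Every intermediate result of this algorithm is a sum of values of $\Pp$-packings.
Hence, over a semiring $\KK[M]$, it only handles those elements of $M$ that occur in such values.

\section{Capturing by cutting}\label{sec:cutting}

Throughout this section $\varepsilon\in(0,1/2)$ is a small constant.
We assume that $n$ is large in terms of all fixed parameters, since smaller instances can be solved by brute force.
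Each algorithm below runs in time
\begin{equation}\label{eq:time}
\sep(n+1)\cdot 2^{(h(\varepsilon)+\Oh(\varepsilon))n+o(n)},
\end{equation}
where the constant in $\Oh(\varepsilon)$ is absolute.
By Proposition~\ref{prop:sep}, this is $\Oh(1.6181^n)$ for a small enough $\varepsilon$.

\subsection{The plan of a solution}

Let $L=\lfloor\varepsilon n\rfloor$, and call a component \emph{large} if it has more than $L$ vertices.
We order vertex sets linearly, putting $Y'\prec Y$ if the least element of their symmetric difference belongs to $Y'$.
Equivalently,
\begin{equation}\label{eq:lex}
Y'\prec Y\iff\text{there is $u\in Y'\setminus Y$ such that every $y\in Y$ with $y<u$ belongs to $Y'$.}
\end{equation}
We say that $Y$ \emph{splits} a set $C$ if $Y\subseteq C$, $|Y|\le t+1$, and some union of components of $C\setminus Y$ has size in $[\lceil L/4\rceil,L]$.

\begin{definition}\label{def:plan}
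Let $F\subseteq V(G)$ satisfy $\tw(G[F])\le t$. Put $X_0=\emptyset$.
For $i=1,2,\dots$, as long as $F\setminus X_{i-1}$ has a large component, do the following:
\begin{itemize}
\item let $c_i$ be the least vertex that lies in a large component of $F\setminus X_{i-1}$;
\item let $Y_i$ be the $\prec$-least set that splits the component containing $c_i$;
\item put $X_i=X_{i-1}\cup Y_i\cup\{c_i\}$.
\end{itemize}
The resulting sequence $(c_1,Y_1,\dots,c_j,Y_j)$ is the \emph{plan} of $F$.
\end{definition}

The set $Y_i$ exists by Lemma~\ref{lem:chunk}.
In each step at least $L/4$ vertices cease to lie in large components, and they never do so again.
Hence $j\le 4n/L\le5/\varepsilon$.

A \emph{candidate} is any sequence $\pi=(c_1,Y_1,\dots,c_j,Y_j)$ of vertices $c_i$ and sets $Y_i$ of size at most $t+1$, where $0\le j\le5/\varepsilon$.
There are $n^{\Oh(1)}$ candidates.
For a candidate we define $X_0,\dots,X_j$ by the same recurrence and put $X=X_j$.
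The size of $X$ is bounded by a constant.

\begin{lemma}\label{lem:verify}
Let $\pi$ be a candidate and let $\tw(G[F])\le t$.
Then $\pi$ is the plan of $F$ if and only if $X\subseteq F$, no component of $F\setminus X$ is large, and the following conditions hold for each $i\in[1,j]$:
\begin{enumerate}[(C1)]
\item some large component $C_i$ of $F\setminus X_{i-1}$ contains $c_i$;
\item no large component of $F\setminus X_{i-1}$ contains a vertex smaller than $c_i$;
\item $Y_i$ splits $C_i$;
\item no set $Y'\prec Y_i$ splits $C_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the first $i-1$ steps of the procedure agree with $\pi$.
Then (C1) and (C2) say that step $i$ takes place and selects $c_i$, while (C3) and (C4) say that it selects $Y_i$.
The procedure stops after step $j$ exactly when $F\setminus X$ has no large component.
\end{proof}

\subsection{Profiles}\label{ss:profiles}

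Fix a candidate $\pi$ and a set $U_0\subseteq X$.
By Proposition~\ref{prop:types} we may assume that $\psi$ includes the requirement that the treewidth is at most $t$.

For $F'\subseteq V(G)\setminus X$ and $U',A'\subseteq F'$, consider the $X$-graph $G[X\cup F']$ with unary predicates for the sets
\[
U_0\cup U',\qquad A',\qquad\text{and}\qquad \{u\in X\cup F' : u<x\}\ \text{ for each }x\in X.
\]
Let $\tp(F',U',A')$ be its $q$-type, where the constant $q$ is fixed in the proof of Lemma~\ref{lem:decide}.
Let $\Tt$ be the monoid of all $q$-types of $X$-graphs with these predicates.
Its size is bounded by a constant.

A \emph{profile} is a function $T$ that assigns a finite set of nonnegative integers to each $\tau\in\Tt$.
Profiles form a monoid under the product
\[
(T_1T_2)(\tau)=\bigcup_{\tau_1\oplus\tau_2=\tau}\bigl(T_1(\tau_1)+T_2(\tau_2)\bigr).
\]
The profile of a pair $(F',U')$ is defined by
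\[
T_{F',U'}(\tau)=\{\,|A'| : A'\subseteq F',\ \tp(F',U',A')=\tau\,\}.
\]
If $F_1$ and $F_2$ are anti-complete, then $G[X\cup F_1\cup F_2]=G[X\cup F_1]\oplus G[X\cup F_2]$.
So for $U_1\subseteq F_1$ and $U_2\subseteq F_2$, Proposition~\ref{prop:types} gives
\begin{equation}\label{eq:mult}
T_{F_1\cup F_2,\,U_1\cup U_2}=T_{F_1,U_1}\,T_{F_2,U_2}.
\end{equation}

We use thickenings with $\Delta=\lfloor L/2\rfloor$.
Two profiles $T$ and $T'$ are \emph{similar} if $T(\tau)^+=T'(\tau)^+$ for all $\tau$.
By Lemma~\ref{lem:thick}(a), similarity is a congruence, so its classes form a monoid $M$.
Let $\sigma(F',U')\in M$ be the class of $T_{F',U'}$.
Since $n/\Delta=\Oh(1/\varepsilon)$, Lemma~\ref{lem:thick}(c) shows that $\sigma$ takes only $n^{\Oh(1)}$ values.
We store each such value as a profile with entries in $[0,n]$, so products and comparisons take polynomial time.

\begin{lemma}\label{lem:decide}
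Suppose that $F'\subseteq V(G)\setminus X$ has no large component, and let $U'\subseteq F'$.
Given only $\pi$, $U_0$, and $\sigma(F',U')$, one can decide in polynomial time whether $(X\cup F',U_0\cup U')$ is a $(t,\psi)$-solution and $\pi$ is the plan of $X\cup F'$.
\end{lemma}
\begin{proof}
Write $F=X\cup F'$ and $T=T_{F',U'}$.
A \emph{test} is a statement of the form
\[
\text{there is $A\subseteq F$ such that $\theta(A)$ holds in $G[F]$ and $|A|\in[\alpha,\beta]$,}
\]
where $\beta-\alpha\ge\Delta$ and $\theta$ is a $\CMSO$ formula.
The formula may use the constants from $X$, the predicate for $U_0\cup U'$, and the predicates $u<x$ for $x\in X$.

\begin{claim}\label{cl:tests}
The property in the lemma is a conjunction of boundedly many tests and negated tests, whose formulas have bounded size.
\end{claim}
\begin{proof}
Being a solution is the test with formula $\psi(U_0\cup U')$ and interval $[0,n]$.
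By Lemma~\ref{lem:verify}, it remains to express (C1)--(C4).
The sets $X_{i-1}$ and $Y_i$ consist of constants, and connectivity is definable.

Condition (C1) is a test with interval $[L+1,L+1+n]$, where $\theta(A)$ says that $A$ is the component of $F\setminus X_{i-1}$ containing $c_i$.
Condition (C2) negates a test with the same interval, where $\theta(A)$ says that $A$ is a component of $F\setminus X_{i-1}$ containing some $u<c_i$.

For the other two conditions we use the interval $[\lceil L/4\rceil,L]$.
We define $C_i$ inside the formula as the component of $F\setminus X_{i-1}$ containing $c_i$, without reference to its size.
Condition (C3) is the test where $\theta(A)$ says that $Y_i\subseteq C_i$ and $A$ is a union of components of $C_i\setminus Y_i$.
Condition (C4) negates the test where $\theta(A)$ says that $A$ is a union of components of $C_i\setminus Y'$ for some $Y'\subseteq C_i$ with $|Y'|\le t+1$ and $Y'\prec Y_i$.
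By \eqref{eq:lex}, the relation $Y'\prec Y_i$ only requires comparisons with elements of $Y_i\subseteq X$, and these are available as predicates.
\renewcommand{\qedsymbol}{$\lrcorner$}
\end{proof}

Let $q$ bound the quantifier ranks and moduli of the formulas in Claim~\ref{cl:tests}.
It depends only on $t$, $\psi$, and $\varepsilon$.

Consider one test, and write $A=A_0\cup A'$ with $A_0\subseteq X$ and $A'\subseteq F'$.
For a fixed $A_0$, the truth of $\theta(A_0\cup A')$ depends only on $\tp(F',U',A')$.
Let $\Tt(A_0)$ be the set of types for which it is true.
The test holds if and only if, for some $A_0\subseteq X$ and $\tau\in\Tt(A_0)$, the set $T(\tau)$ meets $[\alpha-|A_0|,\beta-|A_0|]$.
By Lemma~\ref{lem:thick}(b), this can be read off from $T(\tau)^+$, which is determined by $\sigma(F',U')$.
\end{proof}

\subsection{Solutions of bounded treewidth}

\begin{proof}[Proof of Theorem~\ref{thm:cmso}]
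Let $\KK$ be a semiring, let $\omega\colon V(G)\to\KK$, and write $\omega(U)=\prod_{v\in U}\omega(v)$.
We show how to compute the sum of $\omega(U)$ over all $(t,\psi)$-solutions $(F,U)$.

This suffices for the theorem.
To count by size, take $\KK=\mathbb N[z]$ and $\omega(v)=z$.
To count optimal solutions, take the semiring of pairs (weight, multiplicity).
Its product adds weights and multiplies multiplicities, and its sum keeps the heavier pair, adding multiplicities in case of a tie.
An optimal solution is recovered by tracing the computation backwards.

Fix a candidate $\pi$ and a set $U_0\subseteq X$, and use the notation of Section~\ref{ss:profiles}.
Let $\Pp$ consist of all nonempty connected sets $P\subseteq V(G)\setminus X$ with $|P|\le L$ and $\tw(G[X\cup P])\le t$.
For $P\in\Pp$ put
\[
f(P)=\sum_{U'\subseteq P}\omega(U')\,[\sigma(P,U')]\ \in\ \KK[M].
\]
We have $|\Pp|\le2^{h(\varepsilon)n}$.
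Each $f(P)$ is computed in time $4^{L}n^{\Oh(1)}$, by trying all $U',A'\subseteq P$ and using Proposition~\ref{prop:types}.
Apply Theorem~\ref{thm:packing} to $G-X$.
By \eqref{eq:mult}, its output is
\[
\sum_{F'\text{ a $\Pp$-packing}}\ \sum_{U'\subseteq F'}\omega(U')\,[\sigma(F',U')].
\]
As $\sigma$ takes $n^{\Oh(1)}$ values, each operation in $\KK[M]$ has polynomial cost.

Add up the coefficients of the classes accepted by Lemma~\ref{lem:decide}, and multiply the result by $\omega(U_0)$.
If $(F,U)$ is a solution and $F$ has plan $\pi$, then $F\setminus X$ is a $\Pp$-packing.
So we have obtained the sum of $\omega(U)$ over exactly those solutions $(F,U)$ for which $F$ has plan $\pi$ and $U\cap X=U_0$.

Every solution satisfies this for exactly one of the $n^{\Oh(1)}$ pairs $(\pi,U_0)$.
Summing over these pairs gives the required value in time~\eqref{eq:time}.
\end{proof}

\subsection{Solutions excluding a minor}

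Now the set $X$ has $\Oh(\sqrt n)$ vertices, so we can still afford to guess it.
We no longer need it to be canonical.

\begin{proof}[Proof of Theorem~\ref{thm:minor}(a)]
By Lemma~\ref{lem:shatter}, an optimal set $F$ contains a set $X$ of size $\Oh(\sqrt n)$ such that all components of $F\setminus X$ have at most $\varepsilon n$ vertices.
We try all $2^{o(n)}$ sets $X$ of this size with $G[X]\in\Cc$.

Let $\Ll$ be the list of $X$-graphs in $\Cc$ with at most $c(|X|+1)$ vertices, where $c$ comes from Proposition~\ref{prop:rep}.
These graphs have $\Oh(\sqrt n)$ edges, so $\Ll$ has size $2^{\Oh(\sqrt n\log n)}$ and can be generated within this time.
Let $M$ be the monoid of $\Cc$-equivalence classes of $X$-graphs.
The $X$-graphs outside $\Cc$ form one class, and every other class has a member in $\Ll$.

To test $J$ and $J'$ for equivalence, it suffices to compare $J\oplus K$ with $J'\oplus K$ for $K\in\Ll$.
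Indeed, if $K\notin\Cc$ then neither graph is in $\Cc$, and any $K\in\Cc$ may be replaced by an equivalent member of $\Ll$.
Consequently, in time $2^{o(n)}$ we can compute the multiplication table of $M$, and the class of any $X$-graph with at most $n$ vertices.

Let $\Pp$ consist of all nonempty connected subsets of $V(G)\setminus X$ of size at most $\varepsilon n$, and let $\KK$ be the $(\max,+)$ semiring.
Let $f(P)\in\KK[M]$ be the class of $G[X\cup P]$, with the weight of $P$ as its coefficient.
Apply Theorem~\ref{thm:packing} to $G-X$.
For every class, we obtain the largest weight of a $\Pp$-packing $F'$ such that $G[X\cup F']$ lies in that class.
Take the best value among the classes contained in $\Cc$, add the weight of $X$, and maximize over $X$.
Tracing the computation backwards gives an optimal set, and the running time is~\eqref{eq:time}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}(b)]
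We may assume that $|V(H)|\le n$.
By Lemma~\ref{lem:shatter} and exhaustive search, find a set $X_H$ of size $\Oh(\sqrt n)$ such that all components of $H-X_H$ have at most $\varepsilon n$ vertices.
Two components $Q$ and $Q'$ are of the same \emph{kind} if the identity on $X_H$ extends to an isomorphism from $H[X_H\cup Q]$ to $H[X_H\cup Q']$.
Let $n_1,\dots,n_r$ be the numbers of components of the different kinds.

\begin{claim}\label{cl:kinds}
We have $\prod_{i=1}^r(n_i+1)\le2^{\varepsilon n+o(n)}$.
\end{claim}
\begin{proof}
At most $\varepsilon n$ components have more than $1/\varepsilon$ vertices.
Since $n_i+1\le2^{n_i}$, their kinds contribute a factor of at most $2^{\varepsilon n}$.
It suffices to show that the remaining components are of $\Oh(\sqrt n)$ kinds.

We use a standard contraction argument.
Start with the edgeless graph $J$ on $X_H$ and go through the components $Q$.
If two vertices of $N_H(Q)$ are not yet adjacent in $J$, join one such pair and call $Q$ \emph{used}.
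The final graph $J$ is a minor of $H$, so it is $d$-degenerate.
Hence at most $d|X_H|$ components are used, and $J$ has at most $2^d|X_H|+1$ cliques, each of size at most $d+1$.
The neighborhood of every unused component is one of these cliques.
For each clique, the components with this neighborhood and with at most $1/\varepsilon$ vertices are of boundedly many kinds.
\renewcommand{\qedsymbol}{$\lrcorner$}
\end{proof}

Consider each of the $2^{o(n)}$ isomorphisms $g$ from $H[X_H]$ onto an induced subgraph $G[X]$.
Let $\Pp$ consist of the sets $P\subseteq V(G)\setminus X$ such that $g$ extends to an isomorphism from $H[X_H\cup Q]$ to $G[X\cup P]$ for some component $Q$.
The kind $i$ of $Q$ is determined by $P$, and we put
\[
f(P)=z_i\ \in\ \mathbb Z[z_1,\dots,z_r]/(z_1^{n_1+1},\dots,z_r^{n_r+1}).
\]
Isomorphism of vertex-colored graphs can be tested in time $2^{o(n)}$~\cite{BKL83}, so $\Pp$ and $f$ are found in time $2^{h(\varepsilon)n+o(n)}$.
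By Claim~\ref{cl:kinds}, one ring operation takes time $2^{2\varepsilon n+o(n)}$.

Apply Theorem~\ref{thm:packing} to $G-X$.
The coefficient of $\prod_i z_i^{n_i}$ in the result counts the sets $F$ for which $g$ extends to an isomorphism from $H$ to $G[F]$.
Summing over $g$ counts each induced copy of $H$ exactly $\kappa$ times, where $\kappa$ is the number of maps $X_H\to V(H)$ that extend to an automorphism of $H$.
We compute $\kappa$ with $2^{o(n)}$ isomorphism tests and divide by it.
The running time is~\eqref{eq:time}.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that sparse induced subgraphs can be found, and in the case of bounded treewidth also counted, in time governed by the maximum number of minimal separators rather than that of PMCs.
The growth rate of $\sep(n)$ lies between $1.4457^n$~\cite{GM18} and $\varphi^n$, so the algorithms may be faster than our analysis shows.

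Two questions are not resolved here.
First, our regions come from minimal separators of the graphs $G_i$, which may be far more numerous than those of $G$.
Hence Theorem~\ref{thm:cmso} does not count solutions in time polynomial in the number of PMCs of the given graph, which is the stronger form of the question in~\cite{FTV15}.
Second, we do not improve the $\Oh(1.7347^n)$ bound for {\sc Treewidth} and {\sc Minimum Fill-in}~\cite{FV10}.
In those problems there is no sparse solution to cut into small pieces, and a PMC with three large components seems hard to avoid.

\end{document}
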